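# Unbounded mass solutions for the Keller–Segel equation in planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem $-\Delta u+u=\lambda e^u$ in $\Omega$, $\partial_\nu u=0$ on $\partial\Omega$, in an arbitrary smooth bounded planar domain. We describe all sequences of solutions whose mass $m=\int_\Omega\lambda e^u$ tends to infinity. The functions $u/m$ converge to a solution of a free boundary problem, and the mass is carried by curves and by a two-dimensional set. Wherever $\lim u/|\ln\lambda|<1$, the solutions split into separated bubbles. If this holds everywhere, then $m\in4\pi\mathbb N+O(\lambda^\alpha)$, although the number of bubbles diverges. Conversely, we construct solutions with prescribed numbers of interior and boundary bubbles, up to a sharp bound of order $|\ln\lambda|$. In the disk we determine all radial limits of $u/|\ln\lambda|$.

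## 1. Introduction

Cells that release a chemical and climb its gradient may aggregate. The classical model for this, due to Keller and Segel [KS], is
$$v_t=\Delta v-\operatorname{div}(v\nabla u),\qquad u_t=\Delta u-u+v,$$
with no-flux boundary conditions. At a steady state $ve^{-u}$ is a constant $\lambda>0$, and
$$-\Delta u+u=\lambda e^u\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Throughout, $\Omega\subset\mathbb R^2=\mathbb C$ is smooth, bounded and connected, $G$ is the Neumann Green's function of $-\Delta+1$, and
$$m=\int_\Omega\lambda e^u=\int_\Omega u,\qquad L=\ln(1/\lambda).$$
We omit the index in sequences of solutions.

Solutions with bounded mass are well understood. By work of Senba and Suzuki [SeS] and Wang and Wei [WW], as $\lambda\to0$ they concentrate at $k$ interior and $l$ boundary points, and $m\to4\pi(2k+l)$. Del Pino and Wei [dPW] showed that every fixed pair $(k,l)$ occurs.

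Solutions with $m\approx L$ were found by Pistoia and Vaira [PV] in the ball. Del Pino, Pistoia and Vaira [dPPV] found them in planar domains, along a sequence of values of $\lambda$. Both families form a layer on the boundary. Bonheure, Casteras and Noris [BCN] obtained radial solutions with interior layers. Bonheure, Casteras and Román [BCR] combined a boundary layer with a bubble at the center of the disk. A related construction for the Liouville equation is in [KPV].

Each of these papers builds a particular family. To our knowledge, they leave open what an arbitrary sequence with $m\to\infty$ looks like, whether any quantization survives, and which masses and patterns occur. These questions are the subject of this paper.

We call a Lipschitz function $U=G*\mu$, with $\mu$ a probability measure on $\overline\Omega$, a *stationary profile* if $U_z^2$ agrees a.e. with a function $Q\in C(\overline\Omega)$ such that
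$$Q_{\bar z}=\tfrac12UU_z\ \text{ in }\Omega,\qquad \tau^2Q\in\mathbb R\ \text{ on }\partial\Omega. \tag{1.2}$$
Here $\tau\in\mathbb C$ is the unit tangent. This is a weak form of $\mu\nabla U=0$. We write $|\nabla U|$ for the continuous function $2|Q|^{1/2}$.

**Theorem 1.1.**

(a) *There is $C=C(\Omega)$ such that every solution of (1.1) satisfies, for all $x$ and $r>0$,*
$$\int_{\Omega\cap B_r(x)}\Big(\lambda e^u+\frac{|\nabla u|}r\Big)\le C(1+mr). \tag{1.3}$$

(b) *If $m\to\infty$, then $\lambda\to0$ and, along a subsequence,*
$$m/L\to\theta\in[0,|\Omega|],\qquad \lambda e^u/m\rightharpoonup\mu,\qquad u/m\to U\ \text{ in }W^{1,q}(\Omega)\ \text{ for }q<2.$$
*The function $U=G*\mu$ is a stationary profile, and $\theta\max U\le1$.*

(c) *Let $U$ be any stationary profile and $Z=\{|\nabla U|=0\}$. There is a relatively closed embedded $C^1$ curve $\Gamma\subset\overline\Omega\setminus Z$, possibly empty or disconnected, on which $U$ is locally constant, such that*
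$$\mu=U1_Z\,dx+2|\nabla U|\,\mathcal H^1|_{\Gamma\cap\Omega}+|\nabla U|\,\mathcal H^1|_{\Gamma\cap\partial\Omega}.$$

The solutions of [BCR] show that both terms on the right of (1.3) are needed. We also classify the limits at the scale $1/m$ (Proposition 4.1).

**Theorem 1.2.** *In the situation of Theorem 1.1(b), let $K$ be a compact subset of $\{x\in\overline\Omega:\theta U(x)<1\}$ and let $s=L^{-3}$. There are $\alpha,c>0$ and, for each small $\lambda$, finitely many points $\xi_i\in\overline\Omega$ with the following properties.*

(a) *$\lambda e^u\le\lambda^\alpha$ in $K\setminus\bigcup_iB_s(\xi_i)$.*

(b) *In $\Omega\cap B_s(\xi_i)$,*
$$u=\ln\frac{8\delta_i^2}{\lambda(\delta_i^2+|x-\xi_i|^2)^2}+O(1),\qquad\delta_i^2=\lambda^{1-\theta U(\xi_i)+o(1)}.$$
*The mass of this set is $8\pi+O(\lambda^\alpha)$ if $\xi_i\in\Omega$, and $4\pi+O(\lambda^\alpha)$ if $\xi_i\in\partial\Omega$.*

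(c) *The points are at distance at least $c/m$ from one another, and the interior ones are at distance at least $c/m$ from $\partial\Omega$.*

*Suppose that $\theta\max U<1$ and $K=\overline\Omega$, and that there are $k$ interior and $l$ boundary points. Then*
$$m=4\pi(2k+l)+O(\lambda^\alpha),\qquad|\nabla\mathcal E(\xi)|=O(\lambda^\alpha),$$
*where $\mathcal E$ is the interaction energy (2.4).*

The strict inequality cannot be dropped. The large constant solution has $\theta U\equiv1$, and its mass varies continuously with $\lambda$.

We turn to existence. For $t\in(0,1]$, let $h_t$ minimize $\int_\Omega(|\nabla h|^2+h^2)$ among functions with $h\ge t$ in $\Omega$ and $h=1$ on $\partial\Omega$. By the theory of the obstacle problem [KiS], $h_t\in W^{2,p}$ for all $p<\infty$, $t\le h_t\le1$, and $-\Delta h_t+h_t=t1_{\{h_t=t\}}$. The ratio
$$\beta(t)=\int_{\partial\Omega}\partial_\nu h_t\Big/\int_\Omega h_t$$
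is continuous, equals $1$ for small $t$, and vanishes at $t=1$. It therefore takes every value in $[0,1]$.

**Theorem 1.3.** *Let $t\in(0,1]$. Let $k,l\ge0$ be integers depending on $\lambda$ such that, as $\lambda\to0$,*
$$2k+l\to\infty,\qquad\frac l{2k+l}\to\beta(t),\qquad\limsup\frac{4\pi(2k+l)}L<\int_\Omega h_t .$$
*Then for every small $\lambda$ there is a solution with exactly $k$ interior and $l$ boundary bubbles, in the sense of Theorem 1.2. It satisfies $m=4\pi(2k+l)+O(\lambda^\alpha)$ for some $\alpha>0$, and $u/m\to h_t/\int_\Omega h_t$. The interior bubbles accumulate only where $h_t$ is minimal.*

By Theorem 1.1(b), the constant $\int_\Omega h_t$ is sharp for this profile. When $\beta(t)<1$, the bubbles fill a set of positive area. When $k$ is fixed, we obtain in every domain the coexistence of points and boundary concentration that [BCR] found in the disk.

Let $1/\kappa(\Omega)$ be the supremum of $\max U$ over all stationary profiles. We show in Section 4 that $\kappa(\Omega)>0$.

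**Corollary 1.4.** *For every $\epsilon>0$ there is $\alpha>0$ such that, for all small $\lambda$:*

(a) *every solution with $m\le(\kappa(\Omega)-\epsilon)L$ has $\operatorname{dist}(m,4\pi\mathbb Z)\le\lambda^\alpha$;*

(b) *for every integer $N\ge1$ with $4\pi N\le(|\Omega|-\epsilon)L$, some solution has $|m-4\pi N|\le\lambda^\alpha$;*

(c) *no solution has $m\ge(|\Omega|+\epsilon)L$.*

For radial profiles in the disk, the necessary conditions of Theorem 1.1 are also sufficient.

**Theorem 1.5.** *Let $\Omega=B_1$, let $U$ be a radial stationary profile, and let $0<\theta\le1/\max U$. There are solutions, defined for all small $\lambda$, such that $u/L\to\theta U$ in $L^1$. Hence these functions $\theta U$ are exactly the nonzero radial limits of $u/L$.*

The solutions we use for this are not radial. The limits form a very large class: for example, $Z$ can be a Cantor set of circles with positive area (Remark 9.2). We do not prove that every stationary profile in a general domain is attained, nor that $\kappa(\Omega)$ is optimal in Corollary 1.4(a).

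The proof of (1.3) rests on the quantity $u_z^2-2u_{zz}$. For the Liouville equation it is holomorphic, and Nagasaki and Suzuki [NS] used it to study blow-up with bounded mass. We combine it with a weak $L^1$ bound for $u_{zz}$ to obtain a sublinear recursion between scales, which needs no bound on $m$.

The equation in (1.2) and the obstacle problem both appear in the work of Sandier and Serfaty [SaS] on Ginzburg–Landau vortices. In the interior, Theorem 1.1(c) is due to Rodiac [R]; we give a proof that includes the boundary. The reduction behind Theorems 1.3 and 1.5 follows the scheme of [dPKM, EGP, dPW]. For the Lin–Ni–Takagi problem, growing numbers of spikes were obtained in [LNW, AWZ]. Section 8 adapts a standard argument for Fekete points [ST], and Section 9 uses displacement convexity in the spirit of [M].

Section 2 introduces the Green's function on the double of $\Omega$. Theorem 1.1 is proved in Sections 3 and 4, and Theorem 1.2 in Section 5. Sections 6 and 7 carry out the reduction, which we apply in Sections 8 and 9.

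## 2. Green's function

By the Riemann and Kellogg–Warschawski theorems, each component of $\partial\Omega$ has a collar conformal to a periodic strip $\{0\le\operatorname{Im}z<c\}$, smoothly up to the boundary. Gluing two copies of $\overline\Omega$ with these charts gives a closed Riemann surface $\Sigma$, with a reflection $\iota$ whose fixed set is $\partial\Omega$.

The Euclidean metric extends evenly to $\Sigma$. In a chart its area element is $dA=\rho\,dz$, where $dz$ is Lebesgue measure and $\rho>0$ is Lipschitz and smooth on each side of $\partial\Omega$. Solutions of (1.1) are the even solutions on $\Sigma$ of
$$-\Delta u+\rho u=\lambda\rho e^u. \tag{2.1}$$
They belong to $W^{3,p}$ for all $p<\infty$, and their mass on $\Sigma$ is $2m$. A measure $\mu$ on $\overline\Omega$ is identified with $\mu+\iota_*\mu$. We fix finitely many charts onto $B_8$ whose discs $B_1$ cover $\Sigma$.

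Let $\mathcal G>0$ be the Green's function of $-\Delta+1$ on $\Sigma$, so that $G(x,y)=\mathcal G(x,y)+\mathcal G(x,\iota y)$. In a chart,
$$\mathcal G(z,w)=-\frac1{2\pi}\ln|z-w|+H(z,w),\qquad H\in C^{1,1/2}. \tag{2.2}$$
Indeed, $H$ is symmetric, $\Delta_zH=\rho\mathcal G$, and $w\mapsto\mathcal G(\cdot,w)$ is $\frac12$-Hölder continuous into $L^4$. For $p<\infty$ and $q<2$ it follows that
$$\|\mathcal G*f\|_{L^p}+\|\nabla\mathcal G*f\|_{L^q}\le C|f|(\Sigma). \tag{2.3}$$
Weak convergence of positive measures implies convergence of their potentials in $W^{1,q}$. The function $\mathcal R(z)=H(z,z)+\frac1{4\pi}\ln\rho(z)$ does not depend on the chart. It is Lipschitz on $\Sigma$, and $C^1$ in $\Omega$ and along $\partial\Omega$.

Let $\mathcal X$ be the manifold of configurations of $k$ distinct points of $\Omega$ and $l$ distinct points of $\partial\Omega$. Adding the mirror images gives $N=2k+l$ points $\xi_i\in\Sigma$. We set
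$$\mathcal E(\xi)=\sum_i\mathcal R(\xi_i)+\sum_{i\ne j}\mathcal G(\xi_i,\xi_j),\qquad A_i=8\pi\Big(\mathcal R(\xi_i)+\sum_{j\ne i}\mathcal G(\xi_i,\xi_j)\Big). \tag{2.4}$$
Up to normalization, $\mathcal E$ is the energy of [dPW]. In $\nabla_{\xi_i}\mathcal E$ the other $N-1$ points are held fixed, and only the tangential part is kept if $\xi_i\in\partial\Omega$.

To $\xi_i$ we attach a chart $z_i$ with $z_i(\xi_i)=0$ and $\rho(0)=1$. It is $x-\xi_i$ if $\xi_i\in\Omega$, the conjugate chart at the mirror point, and a translated and dilated strip coordinate if $\xi_i\in\partial\Omega$. The bounds in (2.2) are uniform in these charts. We fix a smooth cut-off $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[3/2,\infty)$.

As $\lambda\to0$, a quantity is *tame* if it is at most $\lambda^{-o(1)}$, and *negligible* if it is $O(\lambda^\alpha)$ for some $\alpha>0$. These bounds are always uniform in indices and configurations. We write $T$ and $\varepsilon$ for such quantities. They may change from line to line, and $T\varepsilon$ is negligible.

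**Lemma 2.1.** *Suppose that the points $\xi_j$ are $8s$-separated and that $N$ and $1/s$ are tame. Let $f$ be a signed measure with bounded density and $|f|(\Sigma)\le T$. Let $u=\mathcal G*f$, let $\varepsilon_0$ be negligible, and put $M_j=f(B_{\varepsilon_0}(\xi_j))$. For a vector field $Y$ in the chart $z_i$, set*
$$X=\chi(|z_i|/s)Y,\qquad\mathcal F_i(Y)=\int_\Sigma(Xu+\operatorname{div}X)\,df,$$
*where the divergence is taken with respect to $dA$.*

(a) *If $|f|(B_{4s}(\xi_i)\setminus B_{\varepsilon_0}(\xi_i))\le\varepsilon$, then $\mathcal F_i(z)=2M_i-M_i^2/4\pi+O(\varepsilon)$.*

(b) *Suppose that $|f|(\Sigma\setminus\bigcup_jB_{\varepsilon_0}(\xi_j))\le\varepsilon$ and that all $M_j=8\pi+O(\varepsilon)$. Then $\mathcal F_i(e)=32\pi^2\nabla_{\xi_i}\mathcal E\cdot e+O(\varepsilon)$ for each constant unit vector $e$, taken tangent if $\xi_i\in\partial\Omega$.*

*Proof.* Symmetrizing gives $\int Xu\,df=\iint\mathcal K\,df\,df$ with $\mathcal K=\frac12(X_x+X_y)\mathcal G$. Since $X$ has a tame Lipschitz constant, $|\mathcal K|+|\operatorname{div}X|\le T$. We may thus discard the negligible parts of $f$. Near $(\xi_i,\xi_i)$,
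$$\mathcal K=-\frac{(Y(z)-Y(w))\cdot(z-w)}{4\pi|z-w|^2}+\tfrac12\big(Y(z)\cdot\nabla_zH+Y(w)\cdot\nabla_wH\big).$$
For $Y=z$ and both points in $B_{\varepsilon_0}(\xi_i)$, we get $\mathcal K=-1/4\pi+O(\varepsilon)$ and $\operatorname{div}X=2+O(\varepsilon)$. If one point is in that ball and the other is outside $B_{4s}(\xi_i)$, then $\mathcal K=O(\varepsilon)$. This proves (a).

For $Y=e$ the singular term vanishes. By (2.2),
$$\mathcal F_i(e)=64\pi^2\Big(e\cdot\nabla_zH(0,0)+\sum_{j\ne i}e\cdot\nabla_x\mathcal G(\xi_i,\xi_j)\Big)+8\pi\,\partial_e\ln\rho(0)+O(\varepsilon),$$
which is (b). ∎

The contribution to $\mathcal F_i$ of the measure $\lambda e^udA$ is $\int\operatorname{div}(\lambda e^uX)\,dA=0$. In particular, $\mathcal F_i=0$ for solutions.

## 3. The a priori estimate

We prove Theorem 1.1(a). If $m\le1$, it follows from $|\nabla\mathcal G|\le C/\operatorname{dist}$. Assume that $m\ge1$, and work in one of the fixed charts. Put $P=u_z^2-2u_{zz}$. Since $4u_{z\bar z}=\rho(u-\lambda e^u)$,
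$$P_{\bar z}=F:=\tfrac12\rho(u-1)u_z-\tfrac12\rho_z(u-\lambda e^u). \tag{3.1}$$
By (2.3), $F=F_1+F_2$ with $\|F_1\|_{L^{4/3}}\le Cm^2$ and $\|F_2\|_{L^1}\le Cm$, where $F_2=\frac12\rho_z\lambda e^u$.

Let $\mathcal Cf=\frac1{\pi z}*(f1_{B_3})$. Then $P=\mathcal CF+P_0$ with $P_0$ holomorphic in $B_3$. By Lemma A.1 and (2.3), $\int_{B_3}|P|^{1/2}\le Cm$. The same bound holds for $\mathcal CF$, and hence for $P_0$. As $|P_0|^{1/2}$ is subharmonic,
$$|P_0|\le Cm^2\quad\text{in }B_2. \tag{3.2}$$

**Step 1. A recursion.** Fix $x\in B_1$. In the rest of this section, balls of radius $r$, $2r$, $4r$, $s$ or $s_0$ are centered at $x$. Set
$$a(r)=\frac1r\int_{B_r}|\nabla u|,\qquad b(r)=\frac1r\int_{B_r}|P|^{1/2}.$$
Let $r\le1$. Test (2.1) with a cut-off and use $\|u\|_{L^2}\le Cm$. Then apply Lemma A.1. This gives
$$\int_{B_{2r}}(\lambda e^u+|\Delta u|)+r^{-3/4}\|\nabla u\|_{L^{8/7}(B_r)}+\Big(\frac1r\int_{B_r}|D^2u|^{1/2}\Big)^2\le C(a(4r)+mr). \tag{3.3}$$
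The definition of $P$ gives $|\nabla u|\le2|P|^{1/2}+C|D^2u|^{1/2}$. Therefore
$$a(r)\le2b(r)+C(a(4r)+mr)^{1/2}\le2b(r)+\tfrac1{16}a(4r)+C(1+mr).$$
We iterate until the radius lies in $[1,4]$, where $a\le Cm$. For $\gamma\in(0,1]$ this shows that
$$b(r)\le C(1+mr^\gamma)\ \text{ for all }r\le1\quad\Longrightarrow\quad a(r)\le C(1+mr^\gamma)\ \text{ for all }r\le4. \tag{3.4}$$

**Step 2. The exponent $3/4$.** The Hardy–Littlewood–Sobolev inequality gives $\|\mathcal CF_1\|_{L^4}\le Cm^2$. Also $\int_{B_r}|\mathcal CF_2|\le Cmr$. By (3.2) and Hölder's inequality, $b(r)\le C(1+mr^{3/4})$. So (3.4) applies with $\gamma=3/4$.

**Step 3. The exponent $1$.** By Step 2 and (3.3), for $s\le1$,
$$\int_{B_s}u|\nabla u|\le\|u\|_{L^8}\|\nabla u\|_{L^{8/7}(B_s)}\le Cms^{3/4}(1+ms^{3/4}).$$
The other terms of $F$ are bounded by $C(|\nabla u|+|\Delta u|)$. Hence $\int_{B_s}|F|\le C(1+m^2s^{3/2})$ for all $s\le4$. Summing over dyadic annuli, for $r\le s_0\le4$,
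$$\frac1{r^2}\int_{B_r}|\mathcal C(F1_{B_{s_0}})|\le C\int_{B_{s_0}}\frac{|F(w)|}{r+|w-x|}\,dw\le C\Big(\frac1r+m^2s_0^{1/2}\Big). \tag{3.5}$$
With $s_0=4$ and (3.2), we obtain $b(r)\le Cr(m^2+1/r)^{1/2}\le C(1+mr)$. Now (3.4) and (3.3) give (1.3). ∎

## 4. The limit profile

*Proof of Theorem 1.1(b).* Jensen's inequality gives $m/|\Omega|\le L+\ln(m/|\Omega|)$. Thus $m\to\infty$ forces $\lambda\to0$, and
$$m\le(|\Omega|+o(1))L\quad\text{as }\lambda\to0. \tag{4.1}$$
Along a subsequence the stated convergences hold. By (1.3), the mean of $|\nabla U|$ on every ball is at most $C$, so $U$ is Lipschitz. On a fixed ball $B$, Jensen's inequality bounds the mean of $u$ by $L+\ln(2m/|B|)$. Dividing by $L$ gives $\theta U\le1$.

In each chart, $F/m^2\to\frac12\rho UU_z$ in $L^1$. By (3.2), we may assume that $P_0/m^2$ converges locally uniformly in $B_2$. Hence $P/m^2$ converges in $L^1_{\rm loc}(B_2)$ to a function $Q$ with
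$$Q_{\bar z}=\tfrac12\rho UU_z. \tag{4.2}$$
In particular $Q\in W^{1,p}_{\rm loc}$ for all $p<\infty$. Lemma A.1 gives $\int_{B_2}|u_{zz}|^{1/2}\le Cm^{1/2}$, so $u_{zz}/m^2\to0$ in measure. Thus $Q=U_z^2$ a.e. In a strip chart $Q(\bar z)=\overline{Q(z)}$, which gives the boundary condition in (1.2). ∎

Conversely, for every stationary profile, $Q$ extends continuously by reflection and satisfies (4.2) on $\Sigma$. By (2.3), the right side of (4.2) is bounded in $L^{4/3}$ and $\int|Q|^{1/2}\le C$. The argument leading to (3.2) then bounds $Q$ in $L^4$. Consequently
$$\|U\|_{W^{1,8}}\le C(\Omega)\quad\text{for all stationary profiles}, \tag{4.3}$$
and $\kappa(\Omega)>0$.

*Proof of Theorem 1.1(c).* We work on $\Sigma$, with $p>2$.

**Step 1. Outside $Z$.** On a small disc, let $q\in W^{1,p}$ be a square root of $Q$. Then $U_z=\varsigma q$ with $\varsigma=\pm1$ measurable, and $q_{\bar z}=\frac14\varsigma\rho U$ is real. So $q=Y_z$ for a real function $Y\in W^{2,p}$, with $\Delta Y=\varsigma\rho U$ and $\nabla U=\varsigma\nabla Y$.

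After a rotation, $(Y,x_2)$ are $C^1$ coordinates on a rectangle. There $U=\Phi(Y)$ with $\Phi'(Y)=\varsigma$. Mollifying $\Phi$, we find
$$\mu=\rho U-\Delta U=-\Phi''(Y)|\nabla Y|^2$$
against test functions in $W^{1,p}$. The test functions $\eta_1(Y)\eta_2(x_2)|Y_{x_1}|/|\nabla Y|^2$ with $\eta_1,\eta_2\ge0$ show that $\Phi$ is concave. Since $\Phi'=\pm1$, either $\Phi''=0$ or $\Phi''=-2\delta_c$.

By the coarea formula, $\mu$ is locally either zero or $2|\nabla U|\mathcal H^1$ on the curve $\{Y=c\}$. These curves are invariant under $\iota$. Where they meet $\partial\Omega$, they therefore coincide with it or cross it orthogonally. Passing from $\Sigma$ to $\overline\Omega$ halves the density on $\partial\Omega$.

**Step 2. On $Z$.** For $t>0$, write $\chi(|w|/t)\,dw_1\wedge dw_2=d\varpi$, where
$$\varpi=\Big(\int_0^{|w|}\chi(s/t)s\,ds\Big)\,d\arg w$$
is smooth and $|\varpi|\le Ct$. For a cut-off $\eta\ge0$, Stokes' theorem gives
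$$\Big|\int\eta\,\chi(|Q|/t)\det\nabla Q\Big|=\Big|\int d\eta\wedge Q^*\varpi\Big|\le Ct.$$
We have $|\nabla Q|^2=2\det\nabla Q+4|Q_{\bar z}|^2$, and $|Q_{\bar z}|^2\le C|Q|$ by (4.2). So, locally, $\int_{S_t}|\nabla Q|^2\le Ct$, where $S_t=\{0<|Q|<t\}$.

Test $-\Delta U+\rho U=\mu$ with $\varphi\,(1-|Q|/t)_+$, for $\varphi\in C_c^\infty$. The gradient terms are bounded by
$$Ct^{1/2}+Ct^{-1/2}\int_{S_t}|\nabla Q|\le Ct^{1/2}+C|S_t|^{1/2},$$
which tends to $0$ with $t$. Hence $\mu|_Z=U1_Z\,dA$. ∎

**Proposition 4.1.** *In the situation of Theorem 1.1(b), let $x\to x_0\in\Sigma$. Use a chart with $\rho(x_0)=1$, and put $\gamma=|\nabla U|(x_0)$. Along a subsequence, the measures $m^{-2}\lambda e^{u(x+y/m)}dy$ converge locally to $0$ or to $2\Delta\ln\psi$, where, up to a rigid motion,*
$$\psi=\delta^2+|y|^2\ \ (\gamma=0,\ \delta\ge0)\qquad\text{or}\qquad\psi=\cosh\frac{\gamma y_1}2-b\cos\frac{\gamma y_2}2\ \ (\gamma>0,\ 0\le b\le1).$$
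*In particular, every atom of the limit has mass $8\pi$.*

The second family is that of Stuart [St]. It joins the plane layer ($b=0$) to a periodic row of point masses ($b=1$).

*Proof.* Let $v(y)$ be $u(x+y/m)$ minus its mean on $B_1$. By (1.3), $v$ is locally bounded in $W^{1,1}$. Moreover $-\Delta v$ is the measure in the statement multiplied by $\rho$, up to a term that tends to $0$ in $L^4_{\rm loc}$. So $v$ is locally bounded below, and we may assume that it converges in $L^1_{\rm loc}$ and a.e.

The functions $e^{-v/2}$ are locally bounded and satisfy
$$(e^{-v/2})_{zz}=\tfrac14m^{-2}P(x+y/m)\,e^{-v/2}.$$
Use (3.5) with $r=R/m$, and then let $s_0\to0$. The rest of $P/m^2$ converges uniformly near $x_0$. It follows that $m^{-2}P(x+y/m)\to Q(x_0)$ in $L^1_{\rm loc}$.

The limit $\psi\ge0$ of $e^{-v/2}$ is thus a nonzero solution of $4\psi_{zz}=Q(x_0)\psi$. After a rotation, this reads $\psi_{12}=0$ and $\psi_{11}-\psi_{22}=\gamma^2\psi/4$.

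If $\gamma=0$, then $\psi$ is a multiple of $|y|^2$ plus an affine function. If $\gamma>0$, then
$$\psi=c_1e^{\gamma y_1/2}+c_2e^{-\gamma y_1/2}+c_3\cos(\gamma y_2/2+c_4),$$
and $\psi\ge0$ means that $c_1,c_2\ge0$ and $c_3^2\le4c_1c_2$. The list follows. ∎

## 5. Quantization of the mass

We use two known results on sequences of solutions of $-\Delta v=Ve^v$ in a disc, with $C^{-1}\le V\le C$, $|\nabla V|\le C$ and $\int e^v\le C$.

By Brezis and Merle [BM], a subsequence is either locally bounded or tends to $-\infty$ locally uniformly off a finite set $S$. In the second case, $Ve^v$ converges to a sum of Dirac masses on $S$.

Suppose that a closed disc $D$ meets $S$ only at its center, and that the oscillation of $v$ on $\partial D$ is bounded. If $y_0$ is a maximum point of $v$ in $D$, the theorem of Li [Li] gives
$$v=v(y_0)-2\ln\big(1+\tfrac18V(y_0)e^{v(y_0)}|y-y_0|^2\big)+O(1)\quad\text{in }D.$$

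*Proof of Theorem 1.2.* Put $r=L^{-2}$, and let $\bar u(x)$ be the mean of $u$ on $B_r(x)$. By (1.3) and Poincaré's inequality, the means on balls of radii $t$ and $2t$ differ by at most $C(1+mt)$. So $\bar u(x)$ differs from the mean on $B_{s_0}(x)$ by at most $C(\ln L+ms_0)$. Letting first $\lambda\to0$ and then $s_0\to0$, we get
$$\bar u/L\to\theta U\quad\text{uniformly on }\Sigma. \tag{5.1}$$
Choose $\sigma>0$ and an $\iota$-invariant compact neighborhood $K'$ of $K$ in $\Sigma$ on which $\theta U\le1-4\sigma$. Call $\xi$ a *peak* if $\lambda e^{u(\xi)}\ge1$ and $u(\xi)=\max_{B_{8s}(\xi)}u$.

**Step 1. Local structure.** Take any sequence $x\in K'$ with $\lambda e^{u(x)}\ge\lambda^\sigma$. On $B_2$, set
$$v(y)=u(x+ry)+\ln(\lambda r^2)-w(y),$$
where $w$ is the Newtonian potential with $\Delta w=r^2(\rho u)(x+ry)$. This right side is $O(mr^{3/2})$ in $L^4$, so $w\to0$ in $C^1$. Then $-\Delta v=\rho e^we^v$. By (1.3) and (4.1), $\int e^v$ and $\int|\nabla v|$ are bounded.

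By (5.1), the mean $\bar v$ of $v$ is at most $-(4\sigma-o(1))L$. So the second Brezis–Merle alternative holds. Elliptic estimates show that $v-\bar v$ is locally bounded off $S$. Since $v(0)-\bar v\to\infty$, we have $0\in S$.

Li's theorem now gives, on a ball $B_{\eta r}(x)$ with $\eta>0$ fixed,
$$\lambda e^u\asymp\frac{\delta^2}{(\delta^2+\operatorname{dist}(\cdot,\xi)^2)^2},\qquad8\delta^{-2}=\lambda e^{u(\xi)}, \tag{5.2}$$
where $\xi$ is a maximum point of $u$ in that ball. On the boundary of the ball $u=\bar u(x)+O(1)$. Hence $\delta^2=\lambda^{1-\theta U(\xi)+o(1)}\le\lambda^{3\sigma}$. Evaluating (5.2) at $x$ gives $\operatorname{dist}(x,\xi)\le C\lambda^{\sigma/2}$. In particular, $\xi$ is a peak.

By (5.2), all maximum points lie within $C\delta$ of $\xi$. By Schauder estimates and the classification of Chen and Li [CL], $u(\xi+\delta y)-u(\xi)$ converges in $C^2_{\rm loc}$ to $-2\ln(1+|y|^2)$, in a chart with $\rho(\xi)=1$. The maximum point is therefore unique. So if $x$ is itself a peak, then $x=\xi$ and there is no other peak in $B_{8s}(\xi)$.

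The sequence $x$ was arbitrary, so these conclusions hold uniformly on $K'$. Let the $\xi_i$ be the peaks in $K'$. They form an $\iota$-invariant $8s$-separated set, so each lies on $\partial\Omega$ or at distance at least $4s$ from it. This proves (a) and the expansion in (b).

**Step 2. The masses.** Apply Lemma 2.1(a) with $f=\lambda e^udA$ and $\varepsilon_0=\lambda^{\sigma/3}$. We get $2M_i-M_i^2/4\pi=O(\varepsilon)$, while $M_i\ge c$ by (5.2). Hence $M_i=8\pi+O(\varepsilon)$. Half of this mass lies in $\Omega$ when $\xi_i\in\partial\Omega$.

Two peaks at distance $o(1/m)$ would produce an atom of mass at least $16\pi$ in Proposition 4.1. This proves (c).

If $K=\overline\Omega$, there are $O(L)$ peaks. Summing gives $m=4\pi(2k+l)+O(\varepsilon)$, and Lemma 2.1(b) gives $\nabla\mathcal E=O(\varepsilon)$. ∎

Apart from (c), this proof also applies when $\lambda\to0$ and $m$ stays bounded, with $\theta U$ replaced by $0$.

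## 6. The approximate solution

In this section and the next, $\mathcal O\subset\mathcal X$ is a set of configurations depending on $\lambda$. We assume that, for a fixed $\sigma>0$ and some $d_0\le1$ with $1/d_0$ tame,
$$1\le N\le CL,\qquad\operatorname{dist}(\xi_i,\xi_j)\ge d_0\ \ (i\ne j),\qquad A_i\le(1-\sigma)L\qquad\text{on }\mathcal O. \tag{H}$$
Put $d=d_0/L$, $D_i=\{|z_i|<2d\}$ and $\chi_i=\chi(|z_i|/d)$. Define
$$8\delta_i^2=\lambda e^{A_i},\qquad V_i=\frac{8\delta_i^2}{(\delta_i^2+|z_i|^2)^2},\qquad\omega_i=\chi_iV_i\,dz_i,\qquad W_i=\mathcal G*\omega_i.$$
Let $\omega=\sum\omega_i$ and $W=\sum W_i$. Note that $c\lambda^{1/2}\le\delta_i\le\lambda^{\sigma/2}$.

The logarithmic potential of $V_i$ on the plane is $-2\ln(\delta_i^2+|z_i|^2)$. Also $\omega_i(\Sigma)=8\pi+O(\varepsilon)$ and $\int|z_i|\,d\omega_i\le C\delta_i$. With (2.2), this gives
$$W_i=\begin{cases}-2\ln(\delta_i^2+|z_i|^2)+8\pi H(z_i,0)+O(\varepsilon)&\text{in }D_i,\\ 8\pi\mathcal G(\cdot,\xi_i)+O(\varepsilon)&\text{outside }\{|z_i|<d\}.\end{cases} \tag{6.1}$$
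Since $N/d_0\le C/d$, we deduce that
$$W=-2\ln(\delta_i^2+|z_i|^2)+A_i+O(|z_i|/d+\varepsilon)\quad\text{in }D_i. \tag{6.2}$$
Outside the discs $\{|z_i|<d\}$, the maximum principle bounds $8\pi\sum_j\mathcal G(\cdot,\xi_j)$ by $\max A_i+4\ln(1/d)+C$. So $\lambda e^W\le\varepsilon$ there. Writing $\tilde\omega=\lambda e^WdA$, we obtain the error estimate
$$|\tilde\omega-\omega|\le C\sum_i1_{D_i}(|z_i|/d+\varepsilon)V_i\,dz_i+\varepsilon\,dA. \tag{6.3}$$

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and norm of $H^1(\Sigma)$. Trudinger's inequality gives $\|\phi\|_{L^p}\le C\sqrt p\,\|\phi\|$. The norm of $V_i$ in $L^{L/(L-1)}$ is bounded, because $\delta_i\ge c\lambda^{1/2}$. By Hölder's inequality,
$$\int_{D_i}V_i|\phi|^p\,dz_i\le C(CpL)^{p/2}\|\phi\|^p\qquad(p\ge1). \tag{6.4}$$
Summing the exponential series, $\int e^{4|\phi|}d\tilde\omega\le T$ whenever $\|\phi\|\le1/L$. Define
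$$\mathcal J(u)=\tfrac12\|u\|^2-\lambda\int_\Sigma e^u\,dA,\qquad\mathcal B(\phi,\psi)=\langle\phi,\psi\rangle-\int\phi\psi\,d\omega.$$
We have $\int_{D_i}(|z_i|/d+\varepsilon)^2V_i\le\varepsilon$. So (6.3), (6.4) and Hölder's inequality give
$$\|\mathcal J'(W)\|+\|\mathcal J''(W)-\mathcal B\|\le\varepsilon,\qquad\|\mathcal J'''(W+\phi)\|\le T\ \text{ for }\|\phi\|\le1/L. \tag{6.5}$$

Finally, (6.2) gives $\int W\,d\omega_i=8\pi(2L-A_i+2\ln8-2)+O(\varepsilon)$. Since $\|W\|^2=\int W\,d\omega$ and $\sum A_i=8\pi\mathcal E$,
$$\mathcal J(W)=8\pi N(L+\ln8-2)-32\pi^2\mathcal E(\xi)+O(\varepsilon). \tag{6.6}$$

## 7. Invertibility of the linearized operator

For $a=1,2$, set $Z_{ia}=\delta_i(z_i)_a/(\delta_i^2+|z_i|^2)$, so that $-\Delta Z_{ia}=V_iZ_{ia}$. Let
$$\mathcal V=\Big\{\phi\in H^1(\Sigma):\int Z_{ia}\phi\,d\omega_i=0\ \text{ for all }i,a\Big\}.$$

**Lemma 7.1.** *For small $\lambda$ and $\phi\in\mathcal V$ we have $\|\phi\|\le T\eta$, where $\eta=\sup\{\mathcal B(\phi,\psi):\psi\in\mathcal V,\ \|\psi\|\le1\}$.*

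*Proof.* Let $\ell_i=\ln(1+|z_i/\delta_i|^2)$.

**Step 1.** We claim that there are $c,C>0$ such that
$$(1+c)\int\phi^2d\omega_i\le\int_{D_i}|\nabla\phi|^2+C\Big(\int\phi\,d\omega_i\Big)^2+C\Big(\int\ell_i\phi\,d\omega_i\Big)^2. \tag{7.1}$$
Otherwise there is a sequence with $\int\phi^2d\omega_i=1$ and $\int_{D_i}|\nabla\phi|^2\le1+o(1)$, along which the last two integrals tend to $0$. Rescale by $\delta_i$, extend by inversion across $\partial D_i$, and project stereographically. The sequence is then bounded in $H^1(S^2)$.

With $V=8(1+|y|^2)^{-2}$, a weak limit satisfies $\int|\nabla\phi|^2\le\int V\phi^2=1$ and $\int V\phi=0$. It is therefore a first spherical harmonic. By the definition of $\mathcal V$, it is a multiple of $Z_0=(1-|y|^2)/(1+|y|^2)$. But $\int VZ_0\ln(1+|y|^2)<0$, so the limit is zero. This contradiction proves (7.1).

**Step 2.** The function $Y=2\delta_i^2/(\delta_i^2+|z_i|^2)$ satisfies $-\Delta Y-V_iY=-V_i$. Moreover $\chi_iY\in\mathcal V$, $\|\chi_iY\|\le C$ and $\|\chi_iY\|_{L^2}\le C\delta_i$. Testing with $\chi_iY$ gives
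$$\Big|\int\phi\,d\omega_i\Big|\le C\eta+\varepsilon\|\phi\|. \tag{7.2}$$

Next we test with $W_i$, for which $\|W_i\|^2\le CL$. By (6.1), on each $D_j$ it equals a tame constant plus $O(|z_j|/d+\varepsilon)$, with the extra term $-2\ell_i$ when $j=i$. So subtracting negligible multiples of the functions $\chi_jZ_{ja}$ puts $W_i$ in $\mathcal V$. Hence
$$\Big|\int\phi\,d\omega_i-\sum_j\int W_i\phi\,d\omega_j\Big|=|\mathcal B(\phi,W_i)|\le T\eta+\varepsilon\|\phi\|.$$
Using the same expansion with (7.2) and (6.4), we get $|\int\ell_i\phi\,d\omega_i|\le T\eta+\varepsilon\|\phi\|$.

Summing (7.1) over $i$ now gives
$$\eta\|\phi\|\ge\mathcal B(\phi,\phi)\ge\frac c{1+c}\|\phi\|^2-T\eta^2-\varepsilon\|\phi\|^2,$$
and the lemma follows. ∎

**Proposition 7.2.** *Assume (H). For small $\lambda$ there are even functions $u_\xi=W+\phi$, of class $C^1$ in $\xi\in\mathcal O$, such that $\|\phi\|$ and $\int|\lambda e^{u_\xi}dA-\omega|$ are negligible. They have the following properties.*

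(a) *$\mathcal J(u_\xi)$ has the expansion (6.6). If $\xi$ is a critical point of $\xi\mapsto\mathcal J(u_\xi)$ in the interior of $\mathcal O$, then $u_\xi$ solves (1.1).*

(b) *There are continuous vectors $\mathcal F_i(\xi)=32\pi^2\nabla_{\xi_i}\mathcal E+O(\varepsilon)$, tangent for boundary points, such that $u_\xi$ solves (1.1) when they all vanish. In the disk they are equivariant under rotations, reflections and relabeling.*

*Proof.* On $\mathcal V$, the form $\mathcal B$ is the identity minus a compact operator. By Lemma 7.1 it has a tame inverse. By (6.5) and the contraction principle, in a ball of radius $\lambda^\alpha$, with $\alpha$ small, there is a unique $\phi\in\mathcal V$ such that $u=W+\phi$ satisfies
$$(-\Delta+1)u=f:=\lambda e^udA+\sum_{i,a}c_{ia}Z_{ia}\,\omega_i. \tag{7.3}$$
The norm $\|\phi\|$ is negligible. Testing with $\chi_iZ_{ia}$ shows that the $c_{ia}$ are negligible too. The implicit function theorem gives $C^1$ dependence on $\xi$. By uniqueness, $u$ is even, and the construction is equivariant in the disk. The estimate for $\lambda e^u$ and the expansion in (a) follow from (6.3)–(6.6).

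*Proof of (a).* By evenness, the sum in (7.3) has the form $\sum_\mathsf{a}c_\mathsf{a}\zeta_\mathsf{a}$, with one term for each coordinate on $\mathcal X$. Here $\zeta_\mathsf{a}=Z_{ia}\omega_i+\iota_*(Z_{ia}\omega_i)$ for a coordinate of an interior point, and $\zeta_\mathsf{a}=Z_{i1}\omega_i$ for the arclength of a boundary point.

Let $\partial_\mathsf{b}$ be the derivative in one of these coordinates, multiplied by the scale $\delta_j$ of the point that moves. Since $|\nabla A_i|\le T$, all $\partial_\mathsf{b}\ln\delta_i$ are negligible. Hence
$$|\partial_\mathsf{b}\omega-4\zeta_\mathsf{b}|\le\varepsilon\sum_i1_{D_i}V_i\,dz_i,\qquad|\partial_\mathsf{b}\zeta_\mathsf{a}|\le C\sum_i1_{D_i}V_i\,dz_i.$$
Differentiating the constraints gives $\int\partial_\mathsf{b}\phi\,d\zeta_\mathsf{a}=-\int\phi\,d(\partial_\mathsf{b}\zeta_\mathsf{a})=O(\varepsilon)$.

Moreover, $(-\Delta+1)(\chi_iZ_{ia})-Z_{ia}\omega_i$ is negligible in $L^2$. So $\mathcal G*(Z_{ia}\omega_i)=\chi_iZ_{ia}+O(\varepsilon)$ uniformly. It follows that the matrix
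$$\int\partial_\mathsf{b}u\,d\zeta_\mathsf{a}=4\int(\mathcal G*\zeta_\mathsf{a})\,d\zeta_\mathsf{b}+O(\varepsilon)$$
is a negligible perturbation of a diagonal matrix with entries bounded below. Its size is tame, so it is invertible. At a critical point $\sum_\mathsf{a}c_\mathsf{a}\int\partial_\mathsf{b}u\,d\zeta_\mathsf{a}=0$ for all $\mathsf b$. Thus all $c_\mathsf{a}$ vanish.

*Proof of (b).* Define $\mathcal F_i$ by Lemma 2.1, with $s=2d$ and $f$ as in (7.3). Part (b) of that lemma gives the expansion. The measure $\lambda e^udA$ contributes nothing, so
$$\mathcal F_i(e_b)=\sum_ac_{ia}\int Z_{ia}(\partial_bu+\partial_b\ln\rho)\,d\omega_i.$$
This is continuous in $\xi$. Insert (6.2), integrating the error terms and $\phi$ by parts and using $|\nabla(Z_{ia}\chi_iV_i)|\le CV_i/\delta_i$. We find
$$\mathcal F_i(e_b)=-\delta_i^{-1}\big(c_*c_{ib}+O(\varepsilon)(|c_{i1}|+|c_{i2}|)\big),$$
where $c_*=4\int_{\mathbb R^2}V_iZ_{i1}^2>0$ is an absolute constant. At boundary points $c_{i2}=0$ by evenness. Hence $\mathcal F_i=0$ implies $c_{i1}=c_{i2}=0$. ∎

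## 8. The proof of Theorem 1.3

The energy $\mathcal E$ has compact sublevel sets in $\mathcal X$, because $\mathcal R$ is bounded and $\mathcal G$ is positive and infinite on the diagonal. Let $\mathcal O=\{\mathcal E<\min\mathcal E+2\}$. Put
$$m_0=4\pi N,\qquad\mu_\xi=\frac2N\sum_i\delta_{\xi_i},\qquad U=h_t\Big/\int_\Omega h_t.$$
On $\Sigma$ we have $U=\mathcal G*\mu$ with $\mu=\mu'+\mu''$. The part $\mu'$ has bounded density and mass $2(1-\beta)$, and is carried by $\{U=\min U\}$. The part $\mu''$ has bounded density on $\partial\Omega$, where $U=\max U$, and has mass $2\beta$. Here $\beta=\beta(t)$.

**Lemma 8.1.** *Uniformly for $\xi\in\mathcal O$,*
$$\mu_\xi\rightharpoonup\mu,\qquad\operatorname{dist}(\xi_i,\xi_j)\ge e^{-o(m_0)}\ \ (i\ne j),\qquad A_i\le m_0(\max U+o(1)).$$
*The interior points accumulate only on $\{U=\min U\}$.*

*Proof.* Take any sequence $\xi\in\mathcal O$. Along a subsequence, the parts of $\mu_\xi$ off and on $\partial\Omega$ converge to measures $\tilde\mu'$ and $\tilde\mu''$. These have the same masses as $\mu'$ and $\mu''$. Let $\tilde\mu=\tilde\mu'+\tilde\mu''$ and $\tilde U=\mathcal G*\tilde\mu$.

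Define
$$q_i(x)=4\pi\mathcal R(x)+4\pi\mathcal G(x,\iota x)+8\pi\sum_{\xi_j\ne\xi_i,\iota\xi_i}\mathcal G(x,\xi_j),$$
omitting the middle term if $\xi_i\in\partial\Omega$. When only $\xi_i$ and its mirror image move, $\mathcal E$ changes as $q_i/2\pi$ for an interior point and as $q_i/4\pi$ for a boundary point. Hence $q_i(\xi_i)\le q_i(x)+8\pi$, for a.e. $x\in\Omega$ or a.e. $x\in\partial\Omega$ respectively.

Average over a probability measure $\tau$ with bounded density on $\Omega$, respectively on $\partial\Omega$. The potential $\mathcal G*\tau$ is continuous, so
$$q_i(\xi_i)\le m_0(a'+o(1))\ \text{ for interior points},\qquad q_i(\xi_i)\le m_0(a''+o(1))\ \text{ for boundary points}. \tag{8.1}$$
Here $a'$ and $a''$ are the infima of $\int\tilde U\,d\tau$ over the two classes of measures.

Suppose that $\xi_i\to x$, and let $d_i$ be the distance from $\xi_i$ to the nearest other point. Separating that point and truncating $\mathcal G$ in the remaining sum gives
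$$\liminf\frac{q_i(\xi_i)-2\ln(1/d_i)}{m_0}\ge\tilde U(x). \tag{8.2}$$
Thus $\tilde U\le a'$ on the support of $\tilde\mu'$, and $\tilde U\le a''$ on the support of $\tilde\mu''$. Therefore
$$\int\tilde U\,d\tilde\mu\le2(1-\beta)a'+2\beta a''\le\int\tilde U\,d\mu<\infty.$$
On the other hand,
$$\int U\,d\tilde\mu\ge2(1-\beta)\min U+2\beta\max U=\int U\,d\mu.$$
It follows that $\|\tilde U-U\|^2=\int(\tilde U-U)\,d(\tilde\mu-\mu)\le0$.

So $\tilde U=U$, $a'=\min U$ and $a''=\max U$. Comparing (8.1) with (8.2) now gives $\ln(1/d_i)=o(m_0)$, and $U(x)=\min U$ for limits of interior points. Finally, $A_i=q_i(\xi_i)+O(1+|\ln d_i|)$. ∎

*Proof of Theorem 1.3.* By hypothesis $\limsup m_0\max U/L<1$. So Lemma 8.1 gives (H). Maximize $\mathcal J(u_\xi)$ over the compact set $\{\mathcal E\le\min\mathcal E+1\}$. By Proposition 7.2(a), a maximum point satisfies $\mathcal E\le\min\mathcal E+O(\varepsilon)$. It is therefore a critical point, and $u_\xi$ is a solution.

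The measure $\lambda e^{u_\xi}dA$ is negligibly close to $\omega$. Hence $m=4\pi N+O(\varepsilon)$, and $u_\xi/m\to U$ by Lemma 8.1.

Theorem 1.2 applies with $K=\overline\Omega$. Both its peaks and our points $\xi_i$ are $\lambda^{o(1)}$-separated, and each carries mass $8\pi+O(\varepsilon)$ within a negligible distance. The two sets are thus in a one-to-one correspondence that commutes with $\iota$. So there are exactly $k$ interior and $l$ boundary bubbles. ∎

*Proof of Corollary 1.4.* Part (c) is (4.1). For (a) and (b), it suffices to show that every sequence $\lambda\to0$ has a subsequence along which the error is negligible.

In (a), along a subsequence, either $m$ is bounded or Theorem 1.1(b) holds with $\theta\max U<1$. Section 5 covers both cases.

In (b), write $N=2k+l$ with $l\in\{0,1\}$. If $N\to\infty$, use Theorem 1.3 with $t=1$. If $N$ is constant, then $\mathcal O$ is a fixed relatively compact set. So (H) holds and the same maximization applies. ∎

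## 9. The proof of Theorem 1.5

Let $I$ and $K$ be the positive solutions of $w''+w'/r=w$ on $(0,1]$ with
$$I(0)=1,\qquad K'(1)=0,\qquad r(I'K-IK')=1,$$
as in [BCR, Lemma 2.1]. The uniform probability measure on the circle of radius $r'$ has potential $\frac1{2\pi}I(\min(r,r'))K(\max(r,r'))$.

We describe a radial probability measure by its nondecreasing quantile function $r(y)$, $0<y<1$. Its energy is
$$E=\frac1\pi\iint_{y<y'}I(r(y))K(r(y'))\,dy\,dy'.$$
Use the variable $t=\ln(I/K)$ in place of $r$. Then $dt/dr=1/(rIK)$, and
$$\frac{d\ln I}{dt}=rI'K\in(0,1],\qquad\frac{d\ln K}{dt}=rI'K-1,\qquad(rI'K)'=r(IK+I'K').$$
The last quantity is positive, because $rI'=\int_0^rsI\le r^2I/2$ and $r|K'|=\int_r^1sK\le K/2$. So $\ln I$ and $\ln K$ have positive second derivatives in $t$. Hence $E$ is strictly convex in the function $t(y)$.

The first variation of $E$ is $\frac1\pi\int\Lambda\,\dot t\,dy$, where, with $r=r(y)$,
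$$\Lambda(y)=rIK\Big(I'(r)\int_y^1K(r(y'))\,dy'+K'(r)\int_0^yI(r(y'))\,dy'\Big).$$
On an interval where $r(y)$ is constant, $\Lambda$ is affine and strictly decreasing. If $r<1$ and the interval is maximal, $\Lambda$ goes from $2\pi rIK\,U'(r-)$ to $2\pi rIK\,U'(r+)$. Here $U$ is the potential of the measure. If $r(y)$ is not the radius of a charged circle, then $\Lambda=2\pi rIK\,U'(r)$.

A *ring profile* is the potential of a probability measure carried by finitely many circles with rational masses, such that $U'(r-)+U'(r+)=0$ on each interior circle. Ring profiles are stationary. The interior radii of a ring profile form a critical point of $E$ with positive definite Hessian.

**Lemma 9.1.** *Every radial stationary profile $U$ is a uniform limit of ring profiles.*

*Proof.* Let $r(y)$ be the quantile function of $\mu$. Let $S$ be the complement in $[0,1]$ of the open intervals on which $r$ is constant. Partition $(0,1)$ by the points $\lfloor ny\rfloor/n$, $y\in S$.

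Minimize $E$ among the nondecreasing step functions on this partition. If $\mu(\partial\Omega)>0$, require the last value to be $1$. A minimizer $r_n$ exists and is positive, since $K(0+)=\infty$.

No free value of $r_n$ equals $1$. Indeed, $\Lambda>0$ where $r=1$, so lowering the first such value would decrease $E$. Nor can several values coincide. Minimality would make the mean of $\Lambda$ nonpositive on the first of their intervals and nonnegative on the last, whereas $\Lambda$ is strictly decreasing there. So $r_n$ defines a ring profile $U_n$.

The step function that takes the value of $r$ at the midpoint of each interval is admissible for large $n$. It converges to $r$ a.e. Its composition with $K$ is dominated by $K(r(y/2))$, which is integrable because $\int K\,d\mu=2\pi U(0)$. Hence $\limsup E(r_n)\le E(r)$.

By Helly's theorem, a subsequence of $r_n$ converges a.e. to some $\tilde r$, and $E(\tilde r)\le E(r)$ by Fatou's lemma. The function $\tilde r$ is constant on each interval where $r$ is constant, and equals $1$ on the interval where $r=1$. By (4.3), $K(\tilde r)$ is integrable.

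By Theorem 1.1(c), the function $\Lambda$ associated with $r$ has mean zero on each maximal interval where $r$ is a constant less than $1$. It also vanishes a.e. on $S$. So the first variation at $t$ in the direction $\tilde t-t$ is zero. The integrals involved converge absolutely, since $|t|\le C+\ln^+K$ and $yK(r(y))\le C$.

Strict convexity now gives $\tilde r=r$. Thus the measures converge weakly, and $U_n\to U$ uniformly by (4.3). ∎

*Proof of Theorem 1.5.* Necessity follows from Theorem 1.1. The set of $L^1$ limits of families $u/L$ is closed, by a diagonal argument. By Lemma 9.1, we may therefore assume that $U$ is a ring profile and that $\theta\max U<1$.

**Step 1. The configurations.** Let the circles have radii $r_j^0$ and masses $n_j/n$, with $n_j,n\in\mathbb N$. Put $w_j=n_j$ for interior circles and $w_j=2n_j$ for the boundary circle. Choose integers $p$, depending on $\lambda$, with $8\pi np/L\to\theta$.

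In the coordinate $\zeta=\ln x$, consider the points
$$\zeta=\ln r_j+\frac{\eta_{ja}+2\pi i\ell}p,\qquad1\le a\le w_j,\quad0\le\ell<p,$$
subject to
$$\eta_{j,w_j+1-a}=\overline{\eta_{ja}},\qquad\sum_a\eta_{ja}=0.$$
On the boundary circle, $r_j=1$ and the $\eta_{ja}$ are imaginary. The parameters $(r,\eta)$ range over a fixed small ball centered at $(r^0,\eta^0)$, where $\eta^0_{ja}=\pi i(2a-1-w_j)/w_j$.

These configurations have $N=2np$ and are $c/p$-separated. Let $U_r$ be the potential of the circles of radii $r_j$ with the given masses. By convergence of Riemann sums, $A_i/(4\pi N)\to U_r(r_j)$ uniformly for points on the $j$-th circle. So (H) holds if the ball is small.

**Step 2. The limiting forces.** On compact subsets of the cylinder, $\mathcal G$ equals $-\frac1{2\pi}\ln|\sinh\frac{\zeta-\zeta'}2|$ plus a $C^1$ function. We use the identities
$$\sum_{\ell=0}^{p-1}\coth\frac{\zeta-2\pi i\ell/p}2=p\coth\frac{p\zeta}2,\qquad\sum_{\ell=1}^{p-1}\coth\frac{\pi i\ell}p=0$$
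for the singular interaction within one circle. All other terms are Riemann sums of continuous functions. At the point with indices $(j,a)$ we obtain, uniformly in $(r,\eta)$,
$$\frac1p\partial_\zeta\mathcal E\to\Psi_{ja}:=\frac n2r_j\big(U_r'(r_j-)+U_r'(r_j+)\big)-\frac1{4\pi}\sum_{b\ne a}\coth\frac{\eta_{ja}-\eta_{jb}}2.$$
The mean of the one-sided derivatives appears because the singular kernel of a uniform circle contributes opposite amounts on its two sides. On the boundary circle we keep only the imaginary part, which is the second term.

**Step 3. The degree.** For each $j$, the vector $(\Psi_{ja})_a$ satisfies $\Psi_{j,w_j+1-a}=\overline{\Psi_{ja}}$. So $\Psi$ maps the parameters into a space of the same dimension, and $\Psi(r^0,\eta^0)=0$.

The first term of $\Psi_{ja}$ does not depend on $a$ and is a positive multiple of $\partial E/\partial t_j$. Its differential in $r$ is therefore invertible at $r^0$. The second term has zero sum over $a$. Its differential at $\eta^0$ is a nonzero multiple of
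$$\dot\eta\mapsto\sum_{b\ne a}\frac{\dot\eta_a-\dot\eta_b}{\sin^2(\pi(a-b)/w_j)},$$
whose kernel consists of the constants. Hence $D\Psi(r^0,\eta^0)$ is invertible.

Write the forces $\mathcal F_i$ of Proposition 7.2(b) as complex derivatives in the coordinate $\zeta$, and divide them by $32\pi^2p$. By equivariance they define a continuous map between the same spaces as $\Psi$, and they converge uniformly to $\Psi$. By Brouwer's degree, for all small $\lambda$ this map vanishes at a point that tends to $(r^0,\eta^0)$. The corresponding $u_\xi$ solves (1.1), with $m/L\to\theta$ and $u_\xi/m\to U$. ∎

**Remark 9.2.** Every closed set $S\subset[0,1]$ containing $0$ and $1$ is the set of radii of $Z$ for some radial stationary profile.

To see this, let $\varphi_a$ solve $\varphi''+\varphi'/r=\varphi$ with $\varphi_a(a)=1$ and $\varphi_a'(a)=0$. In each gap $(a,b)$ of $S$, choose $c$ at which $\varphi_a'/\varphi_a=-\varphi_b'/\varphi_b$. Define $U'/U$ to be $\varphi_a'/\varphi_a$ on $(a,c)$, $\varphi_b'/\varphi_b$ on $(c,b)$, and $0$ on $S$.

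Then $r|U'|$ is Lipschitz and $(r^2U'^2)'=2r^2UU'$ a.e., which is (1.2). The measure $-\Delta U+U$ equals $U1_{\{|x|\in S\}}\,dx$ plus one positively charged circle in each gap. After normalization, $U$ is a stationary profile. By Theorem 1.5, all these patterns are limits of solutions of (1.1).

## Appendix A. An elliptic estimate

**Lemma A.1.** *Let $v\in W^{2,2}(B_{2r})$ and $1\le q<2$. Then*
$$r^{1-2/q}\|\nabla v\|_{L^q(B_r)}+\Big(\frac1r\int_{B_r}|D^2v|^{1/2}\Big)^2\le C_q\Big(\|\Delta v\|_{L^1(B_{2r})}+\frac1r\|\nabla v\|_{L^1(B_{2r})}\Big).$$

*Proof.* By scaling, take $r=1$. Write $v=v_1+v_2$, where $v_1$ is the Newtonian potential of $1_{B_2}\Delta v$ and $v_2$ is harmonic. Young's inequality bounds $\nabla v_1$ in $L^q(B_2)$ by $C_q\|\Delta v\|_{L^1}$. The Calderón–Zygmund theorem bounds $D^2v_1$ in weak $L^1$, and hence in $L^{1/2}(B_1)$, by the same quantity. Finally, $\nabla v_2$ and $D^2v_2$ are bounded on $B_1$ by $C\|\nabla v_2\|_{L^1(B_2)}$. ∎
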